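\documentclass[11pt, oneside]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\baselineskip=15pt
\title[On Schauder bases and strong factorization]{On Schauder bases of MV-algebras\\ and Oda's strong factorization conjecture\\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the refinement of Schauder bases of finitely presented MV-algebras and lattice-ordered abelian groups. We prove that any two bases have a common refinement when the MV-algebra has dimension at most two, or the group has dimension at most three. In geometric terms this is Oda's strong factorization conjecture in dimension three: two regular fans with the same support, whose cones have dimension at most three, become equal after finitely many blow-ups of each. Blow-ups of two-dimensional cones suffice. Together with Cutkosky's toroidalization theorem, this shows that every birational map between smooth projective threefolds over an algebraically closed field of characteristic zero is a sequence of smooth blow-ups followed by a sequence of smooth blow-downs.
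\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we compare the normal forms of a finitely presented MV-algebra, and we solve the first open case of the problem in toric geometry to which this comparison leads.

MV-algebras are the algebras of the infinite-valued logic of \L ukasiewicz \cite{CDM}. They are usually studied by translation into lattice-ordered abelian groups ($\ell$-groups), through results such as the following:
\begin{itemize}
\item every MV-algebra is the unit interval of an essentially unique $\ell$-group with a strong unit (\textbf{Mundici} \cite{Mundici86});
\item a perfect MV-algebra is determined by its radical, which is the positive cone of an $\ell$-group (\textbf{Di Nola and Lettieri} \cite{DL}).
\end{itemize}
Caramello and Russo \cite{CR} carried this programme to all proper subvarieties of MV-algebras. They decompose the finitely presentable algebras of such a variety into local factors, and they describe the local algebras by $\ell$-groups. Their decompositions come from iterating elementary case distinctions, and from comparing the outcomes of different iterations.

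For the $\ell$-groups at which these translations arrive, the comparison problem takes a sharp form. A finitely presented $\ell$-group or MV-algebra has \emph{Schauder bases}, which play the part of disjunctive normal forms. The case distinction `$h\leq k$ or $k\leq h$' refines a basis, by replacing two of its elements $h,k$ with
\[
h\ominus k,\qquad k\ominus h,\qquad h\wedge k .
\]
Can any two bases be refined in this way until they coincide? Bases correspond to regular fans, and refinements to blow-ups. The question is therefore a form of the \emph{strong factorization conjecture} of Oda and Miyake \cite{Oda}, which predicts that two regular fans with the same support have a common iterated blow-up. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be regular fans in $\R^n$ with the same support, whose cones have dimension at most three. Then some fan can be obtained both from $X$ and from $Y$ by finite sequences of blow-ups of two-dimensional cones.
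\end{theorem}

This answers the question for all finitely presented MV-algebras on two generators and all finitely presented $\ell$-groups on three generators (Theorem \ref{thm:bases}). By work of Cutkosky \cite{Cutkosky}, it also settles Hironaka's strong factorization problem for smooth projective threefolds in characteristic zero (Theorem \ref{thm:threefolds}). We do not prove the conjecture for cones of dimension four or more.

Several weaker statements were known. De Concini and Procesi \cite{DP} showed that blow-ups of $X$ lead to a subdivision of $Y$; Panti's proof of the completeness of the \L ukasiewicz calculus \cite{Panti} rests on this. The \emph{weak} conjecture allows blow-ups and blow-downs in any order. It was proved by Danilov \cite{Danilov} in dimension three and by Morelli \cite{Morelli} and W\l odarczyk \cite{Wlodarczyk} in general, and it is a standard tool for MV-algebras \cite{Mundici11}. The arguments for the strong conjecture in \cite{Morelli} and \cite{AMR} were found to contain a gap \cite{Matsuki}. The local version, along a single valuation, is due to Christensen \cite{Christensen} in dimension three and to Karu \cite{Karu} in general. Da Silva and Karu \cite{DK} proved special cases and proposed an algorithm whose termination they conjectured. The closest earlier result is the theorem of Adiprasito and Pak \cite{AP} that any two triangulations of a polyhedron have a common stellar subdivision. For fans it gives a strong factorization by \emph{weighted} blow-ups, whose intermediate fans need not be regular. To our knowledge, the regular case was open already in dimension three.

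The proof is elementary. We fix a `vertical' lattice vector $c$, and give each two-dimensional cone, with generators $u,v$, the \emph{index} $|\det(u,v,c)|$. Let $m$ be the largest index in the two fans. We show that both fans can be blown up, without exceeding $m$, until they have the same cones of index $m$. The three-dimensional cones adjacent to these can then be made to agree and be cut away, and we conclude by induction on $m$. The main step is to insert a plane of index $m$ into a fan while creating only cones of smaller index, apart from cones on a finite list of planes fixed in advance.

Three ingredients come from earlier work. Measuring a cone against a vertical vector goes back to Morelli's $\pi$-desingularization \cite{Morelli, AMR}. Inserting a plane by blowing up the cones that it crosses is the method of \cite{DP}. The rule used in Proposition \ref{prop:sweep} is a version of the longest-edge bisection of meshes \cite{Rivara}.

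The paper is organized as follows. Sections \ref{sec:fans} and \ref{sec:MV} contain the background on fans and on Schauder bases. Section \ref{sec:index} introduces the index, and section \ref{sec:lines} proves the insertion result. Theorem \ref{thm:main} is proved in section \ref{sec:proof}; its proof uses no result from the literature. Section \ref{sec:applications} gives the applications.

\section{Preliminaries on fans}\label{sec:fans}

A \emph{regular fan} $X$ in $\R^n$ is a finite set of cones, each generated by part of a basis of $\Z^n$, which is closed under taking faces and in which any two cones meet in a common face. Its \emph{support} $|X|$ is the union of its cones. The primitive generators of the one-dimensional cones are called \emph{vertices}. The cones of dimension two and three are called \emph{edges} and \emph{triangles}, and are written $uv$ and $uvx$ in terms of their vertices.

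To \emph{blow up} an edge $uv$ is to replace each cone containing it by two cones, obtained by substituting $u+v$ for $u$ and for $v$ respectively, together with their faces. The result is a regular fan with the same support. In particular the edge $uv$ is \emph{bisected} at $u+v$.

\begin{definition}
A \emph{descendant} of $X$ is a fan obtained from $X$ by finitely many blow-ups of edges. Two regular fans are \emph{confluent} if they have a common descendant.
\end{definition}

To prove that two fans are confluent, we may replace either of them by a descendant. A sequence of blow-ups of a subfan can always be performed in the whole fan.

We say that a linear form $g$ \emph{crosses} an edge $uv$ if $g(u)g(v)<0$. If $g$ crosses no edge of $X$, then on each cone of $X$ we have either $g\geq0$ or $g\leq0$. The same then holds in every descendant of $X$.

\begin{lemma}[De Concini--Procesi \cite{DP}]\label{lem:DP}
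Let $X$ be a regular fan.
\begin{enumerate}[(i)]
\item For each integral linear form $g$, some descendant of $X$ has no edge crossed by $g$.
\item If $Y$ is a regular fan with $|Y|=|X|$, some descendant of $X$ subdivides $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Blow up a crossed edge $uv$, with $g(u)=a>0$ and $g(v)=-b<0$, whose \emph{spread} $a+b$ is maximal. By symmetry assume $a\geq b$. A new crossed edge joins $u+v$ to a vertex $x$ with $g(x)<0$. Then $ux$ was a crossed edge, so $-g(x)\leq b$, and the new edge has spread at most $a$. Thus the number of crossed edges of spread $a+b$ drops, and no larger spread appears. Hence the process stops.

(ii) Apply (i) in turn to finitely many forms which cut out the cones of $Y$.
\end{proof}

From now on, all fans have cones of dimension at most three.

\begin{lemma}\label{lem:dim2}
Two regular fans with the same support and without triangles are confluent.
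\end{lemma}

\begin{proof}
By Lemma \ref{lem:DP} we may assume that $X$ subdivides $Y$. Let $uv$ be an edge of $Y$ which is not an edge of $X$. Then $u+v$ is a vertex of $X$. Indeed, otherwise $u+v=\alpha p+\beta q$ for an edge $pq$ of $X$ inside $uv$ and integers $\alpha,\beta\geq1$, which forces $\{p,q\}=\{u,v\}$. So $X$ still subdivides the blow-up of $Y$ at $uv$. After finitely many such steps we reach $X$.
\end{proof}

We write $X^+$ for the subfan formed by the triangles of $X$ and their faces. Its support is the closure of the set of points at which $|X|$ has local dimension three, so it depends only on $|X|$.

\begin{lemma}\label{lem:pure}
If $|X|=|Y|$ and $X^+,Y^+$ are confluent, then $X,Y$ are confluent.
\end{lemma}

\begin{proof}
Passing to descendants, we may assume $X^+=Y^+$. The remaining cones of $X$ and of $Y$ generate two fans without triangles, both supported on the closure of $|X|\setminus|X^+|$. They are confluent by Lemma \ref{lem:dim2}. The edges blown up in the process lie in no triangle, so $X^+$ is not affected.
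\end{proof}

If $e$ is an edge of $X$, we write $X\setminus e$ for the fan obtained by deleting $e$ and the triangles containing it. All other cones are kept.

\begin{lemma}[Excision]\label{lem:excision}
Let $|X|=|Y|$, and let $e$ be an edge of both fans which lies in the same triangles in both. If $X\setminus e$ and $Y\setminus e$ are confluent, then so are $X$ and $Y$.
\end{lemma}

\begin{proof}
Let $e=uv$ and $w=u+v$. Let $D$ be the union of the rays of $u$ and $v$ and of the edges $ux$ and $vx$, for all triangles $uvx$. For a descendant $Z$ of $X\setminus e$ or of $Y\setminus e$, put
\[
\widehat Z=Z\cup\{\tau+\R_{\geq0}\,w \mid \tau\in Z,\ \tau\subseteq D\}.
\]
The blow-ups of $X$ and $Y$ at $e$ are $\widehat{X\setminus e}$ and $\widehat{Y\setminus e}$. If $Z'$ is the blow-up of $Z$ at an edge, then $\widehat{Z'}$ is the blow-up of $\widehat Z$ at that edge. So a common descendant $Z$ of $X\setminus e$ and $Y\setminus e$ gives a common descendant $\widehat Z$ of $X$ and $Y$.
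\end{proof}

\section{Preliminaries on MV-algebras}\label{sec:MV}

This section is needed only for the applications. General references are \cite{CDM} and \cite{Mundici11}.

For a regular fan $X$, let $G(X)$ be the $\ell$-group of continuous, positively homogeneous, piecewise linear functions $|X|\to\R$ with integer coefficients. We use the Baker--Beynon duality \cite{Baker, Beynon} in the following form. Up to isomorphism, the finitely presented $\ell$-groups are the groups of this kind. Every isomorphism $G(Y)\to G(X)$ is composition with a homeomorphism $\varphi:|X|\to|Y|$ such that $\varphi$ and $\varphi^{-1}$ are homogeneous and piecewise linear with integer coefficients. The \emph{dimension} of $G(X)$ is the largest dimension of a cone of $X$. It is at most $n$ for a group with $n$ generators.

The \emph{hat} $h_v\in G(X)$ of a vertex $v$ is the function which is linear on each cone, equals $1$ at $v$ and vanishes at the other vertices.

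\begin{definition}
A \emph{Schauder basis} of an $\ell$-group $G$ is the image of the set of hats of a regular fan $X$ under an isomorphism $G(X)\to G$. A \emph{starring} replaces two distinct elements $h,k$ of a basis, with $h\wedge k\neq0$, by $(h-k)\vee0$, $(k-h)\vee 0$ and $h\wedge k$. A \emph{refinement} is the result of finitely many starrings.
\end{definition}

For distinct vertices, $h_u\wedge h_v\neq0$ exactly when $uv$ is an edge. Since $\alpha u+\beta v=(\alpha-\beta)u+\beta(u+v)$, the starring at $h_u,h_v$ produces the hats of the blow-up at $uv$.

For a strong unit $\mathbf u$ of $G$, let $\Gamma(G,\mathbf u)$ be the MV-algebra on the interval $[0,\mathbf u]$. Every finitely presented MV-algebra $A$ is the algebra of McNaughton functions on a rational polyhedron $P$, and we call $\dim P$ the \emph{dimension} of $A$. We have $A\cong\Gamma(G(X),\mathbf u)$, where $|X|$ is the cone over $P\times\{1\}$ and $\mathbf u$ is the last coordinate. A \emph{Schauder basis of $A$} is a Schauder basis of $G(X)$ of which $\mathbf u$ is a linear combination with positive integer coefficients. Such a basis is contained in $A$. Its starrings are again bases of $A$, and they are computed by the MV-terms $h\ominus k$, $k\ominus h$ and $h\wedge k$.

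\section{The index of an edge}\label{sec:index}

In this section and the next we work in $\R^3$. For $\xi=(\xi_1,\xi_2,\xi_3)$ we put
\[
c=(0,0,1),\qquad \pi(\xi)=(\xi_1,\xi_2),\qquad H(\xi)=\xi_1+\xi_2,\qquad \theta(\xi)=\frac{\xi_1}{H(\xi)}.
\]

\begin{definition}
A \emph{strip fan} is a regular fan $X$ in $\R^3$ such that $X=X^+$, and such that every vertex $u$ has $\pi(u)\neq 0$ with both coordinates of $\pi(u)$ non-negative.
\end{definition}

We picture a strip fan through its intersection with the plane $H=1$. There it is a triangulation of a bounded region in the strip $0\leq\theta\leq1$, and $c$ is the vertical direction.

The \emph{normals} of an edge $uv$ are the two primitive integral forms $\pm\det(u,v,\cdot)$. Its \emph{index} and its \emph{width} are
\[
|\det(u,v,c)|\qquad\text{and}\qquad|\theta(u)-\theta(v)|=\frac{|\det(u,v,c)|}{H(u)H(v)}.
\]
An edge is \emph{vertical} if its index is $0$. A strip fan has \emph{index at most $m$} if all its edges do.

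Blowing up an edge creates two kinds of new edges. The two halves of the old edge have the same normals and index as that edge. In each adjacent triangle there is one further edge, which we call the \emph{cut}.

\begin{lemma}\label{lem:triangle}
Let $u_1u_2u_3$ be a triangle of a strip fan. Let $f_1,f_2,f_3$ be the dual basis, and put $c_i=f_i(c)$, so that $c=c_1u_1+c_2u_2+c_3u_3$.
\begin{enumerate}[(i)]
\item The edge opposite to $u_i$ has normal $f_i$ and index $|c_i|$. The cut created by blowing up $u_iu_j$ has normal $f_i-f_j$ and index $|c_i-c_j|$.
\item We have $\gcd(c_1,c_2,c_3)=1$. Some $c_i$ is positive and some $c_i$ is negative. In particular, at most one edge of the triangle is vertical.
\item If $u_1u_2$ is at least as wide as the other two edges, then $c_3\neq0$, $c_1c_3\leq0$ and $c_2c_3\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is immediate. Part (ii) holds because $c$ is primitive, $H(c)=0$ and $H(u_i)>0$. In (iii), the edge $u_1u_2$ has positive width, so $c_3\neq0$. Moreover $\theta(u_3)$ lies between $\theta(u_1)$ and $\theta(u_2)$, so $\pi(u_3)=\alpha\pi(u_1)+\beta\pi(u_2)$ with $\alpha,\beta\geq0$. Since $\pi(c)=0$, we get $c_1=-\alpha c_3$ and $c_2=-\beta c_3$.
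\end{proof}

\begin{proposition}\label{prop:sweep}
Let $m\geq2$ and $\delta>0$, and let $X$ be a strip fan of index at most $m$. Then $X$ has a descendant $X_\delta$ of index at most $m$ such that:
\begin{enumerate}[(i)]
\item all edges of $X_\delta$ have width at most $\delta$;
\item the edges of index $m$ of $X_\delta$ are obtained from those of $X$ by repeatedly bisecting every edge of width greater than $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
As long as some edge has width greater than $\delta$, consider the edges of maximal width, and blow up one of largest index among them. We claim that every cut has index less than $m$.

Let $u_1u_2$ be the chosen edge and $u_1u_2u_3$ an adjacent triangle. By Lemma \ref{lem:triangle}(iii), $c_1c_2\geq0$. If both numbers are non-zero, then $|c_1-c_2|<m$. Suppose instead that $c_1=0$, the case $c_2=0$ being symmetric. Then $u_2u_3$ is vertical, so $u_1u_3$ has the same width as $u_1u_2$. By our choice, $|c_2|\leq|c_3|\leq m$. Since $c_2$ and $c_3$ are coprime and $m\geq2$, the index $|c_2|$ of the cut is less than $m$. This proves the claim.

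So the index stays at most $m$, and edges of index $m$ arise only by bisection. Each edge $uv$ that is blown up satisfies $H(u)H(v)<m/\delta$. Only finitely many lattice points of $|X|$ have $H<m/\delta$, and an edge that has been blown up never reappears. Hence the process stops, and the last fan has the required properties.
\end{proof}

\section{Where fans meet lines}\label{sec:lines}

Fix integers $m\geq1$ and $B\geq0$. We identify the linear form $f(\xi)=p\xi_1+q\xi_2+r\xi_3$ with the triple $(p,q,r)$, so that $f(c)=r$. Put
\begin{gather*}
K=\{(p,q,r)\mid |r|<m\}\ \cup\ \{(p,q,r)\mid |r|=m,\ |p|\leq B,\ |q|\leq B\},\\
L=\{(p,q,m)\in\Z^3\mid |p|\leq B,\ |q|\leq B\}.
\end{gather*}
The set $K$ is convex and symmetric about the origin, and $L$ is a finite subset of it. A strip fan is \emph{$K$-bounded} if the normals of all its edges lie in $K$. An edge is \emph{admissible in a triangle} containing it if the corresponding cut has its normals in $K$. Blowing up an edge which is admissible in every triangle containing it preserves $K$-boundedness.

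\begin{lemma}\label{lem:local}
Let $g\in L$, and let $T$ be a triangle of a $K$-bounded strip fan. If $g$ crosses some edge of $T$, then it crosses an edge which is admissible in $T$.
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{lem:triangle}. If $g(u_i)\neq0$, put $a_i=|g(u_i)|\geq1$ and $h_i=\operatorname{sign}(g(u_i))f_i$. Then $h_i\in K$ and $g=\sum a_ih_i$. The cut of a crossed edge $u_iu_j$ has normal $h_i+h_j$. So we must find a crossed edge with $h_i+h_j\in K$.

Suppose first that $g$ vanishes at a vertex, say $u_3$. Then $u_1u_2$ is crossed, and
\[
h_1+h_2=\frac{g+(a_2-1)h_1+(a_1-1)h_2}{a_1+a_2-1}
\]
is a convex combination of elements of $K$.

Suppose now that $g$ vanishes at no vertex. Number the vertices so that the crossed edges are $u_1u_3$ and $u_2u_3$. Put $t_i=h_i(c)$. Then $|t_i|=|c_i|\leq m$ and
\[
a_1t_1+a_2t_2+a_3t_3=m .
\]

\emph{Case 1: $t_3\neq0$.} If $t_it_3<0$ for some $i\in\{1,2\}$, then $|t_i+t_3|<m$ and we are done. Otherwise the displayed equation gives $t_3>0$ and $t_1,t_2\geq0$. By Lemma \ref{lem:triangle}(ii), $t_1$ and $t_2$ are not both zero; say $t_2>0$. Then
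\[
0<t_1+t_3\leq m-a_2t_2<m,
\]
so $h_1+h_3\in K$.

\emph{Case 2: $t_3=0$.} Then $t_1$ and $t_2$ are coprime and of opposite signs. If $|t_i|<m$ for some $i\in\{1,2\}$, then $h_i+h_3\in K$. Otherwise $m=1$, and we may assume $t_1=1$ and $t_2=-1$. In this case $h_1\in L$ and $a_1=a_2+1$, so
\begin{equation}\label{eq:between}
g=h_1+a_2(h_1+h_2)+a_3h_3 .
\end{equation}
Let $s$ be the common sign of $g(u_1)$ and $g(u_2)$. The forms $h_1+h_2$ and $h_3$ vanish at $c$, so they factor through $\pi$. At $(u_1,u_3)$ they take the values $(s,0)$ and $(0,-s)$ respectively. Hence, with $\kappa=s/\det(\pi u_1,\pi u_3)$,
\[
(h_1+h_2)(\xi)=\kappa\det(\pi\xi,\pi u_3),\qquad h_3(\xi)=\kappa\det(\pi\xi,\pi u_1).
\]
Both $\pi u_1$ and $\pi u_3$ have non-negative coordinates. Therefore corresponding coefficients of $h_1+h_2$ and $h_3$ never have opposite signs. By \eqref{eq:between}, each coefficient of $h_1+h_3$ lies between the corresponding coefficients of $h_1$ and $g$. Both of these forms are in $L$, so $h_1+h_3\in L$.
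\end{proof}

\begin{lemma}\label{lem:global}
Let $g\in L$, and let $X$ be a $K$-bounded strip fan. If $g$ crosses some edge of $X$, then it crosses an edge which is admissible in every triangle containing it.
\end{lemma}

\begin{proof}
Let $k\geq1$ be the number of crossed edges. In the plane $H=1$, these edges meet the line $g=0$ in $k$ distinct points. A triangle has at most two crossed edges. If it has two, they give consecutive points on the line, and these points determine the triangle. So at most $k-1$ triangles have two crossed edges.

By Lemma \ref{lem:local}, each of these triangles has at most one crossed edge which is not admissible in it, and the other triangles have none. So at most $k-1$ crossed edges are excluded.
\end{proof}

An arbitrary sequence of such blow-ups need not stop, because it may circle forever around a vertical edge. A priority rule prevents this.

\begin{proposition}\label{prop:insert}
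Let $g\in L$. Every $K$-bounded strip fan has a $K$-bounded descendant in which $g$ crosses no edge.
\end{proposition}

\begin{proof}
Call a crossed edge $uv$ \emph{urgent} if it is vertical and $\{g(u),g(v)\}\neq\{1,-1\}$. An urgent edge is admissible in every triangle containing it. Indeed, $c=\alpha u+\beta v$ for integers with $\alpha\beta<0$. The numbers $\alpha g(u)$ and $\beta g(v)$ have the same sign, and their sum is $m$. Hence each cut has index
\[
|\alpha|+|\beta|<|\alpha g(u)|+|\beta g(v)|=m .
\]

We proceed as follows. If there is an urgent edge, we blow it up. If there is none, but some edge is crossed, we blow up an edge given by Lemma \ref{lem:global}. All the fans obtained are $K$-bounded, so it remains to prove that the process stops.

Suppose it does not. By K\"onig's lemma there is a sequence $T_0\supset T_1\supset\cdots$ of triangles occurring in the process, where $T_{k+1}$ is one of the two halves into which $T_k$ is divided by the blow-up of a crossed edge $uv$. Thus $T_{k+1}$ is obtained by replacing $u$ or $v$ with $u+v$, and
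\[
|g(u+v)|<\max(|g(u)|,|g(v)|).
\]
We shall repeatedly discard finitely many initial terms of this sequence.

\emph{Step 1: some vertex is never replaced.} Once all three vertices of $T_k$ have been replaced, the maximum of $|g|$ on the vertices is strictly smaller than it was for $T_k$. This cannot happen infinitely often. So we may assume that all the $T_k$ share a vertex $u$. Denote the two other vertices by $y$ and $z$. Each step is of one of two types:
\begin{enumerate}[(a)]
\item $y$ is replaced by $y+u$, or $z$ is replaced by $z+u$;
\item $y$ or $z$ is replaced by $y+z$.
\end{enumerate}
If a vertex is changed only by steps of type (a), then it is changed finitely often. Indeed, each such step requires its $g$-value to have the sign opposite to that of $g(u)$, and adds $g(u)$ to this value. In particular, there are infinitely many steps of type (b).

\emph{Step 2: some vertical edge is never blown up.} Put $\phi(x)=\det(u,x,c)$. Then $|\phi(y)|$ and $|\phi(z)|$ are the indices of $uy$ and $uz$, so they are at most $m$ and not both zero. Steps of type (a) do not change $\phi(y)$ or $\phi(z)$. Steps of type (b) replace one of them by their sum.

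If $\phi(y)\phi(z)>0$ at some stage, this inequality persists, and every later step of type (b) increases $|\phi(y)|+|\phi(z)|$. This is impossible, as the sum is at most $2m$. So $\phi(y)\phi(z)\leq0$ at all stages. A step of type (b) after which the product is negative decreases $|\phi(y)|+|\phi(z)|$. Hence at some stage one of the two numbers vanishes; say $\phi(y)=0$.

From then on, every step of type (b) replaces $z$, since replacing $y$ would make the product positive. So $y$ is changed only by steps of type (a), and it is eventually constant. We may therefore assume that all the $T_k$ share the vertical edge $uy$, and that every step blows up $uz$ or $yz$ and replaces $z$ by $z+u$ or $z+y$ accordingly.

\emph{Step 3: conclusion.} The edges $uz$ and $yz$ are not vertical, by Lemma \ref{lem:triangle}(ii), so they are not urgent. They are blown up while $uy$ is present, so $uy$ is not urgent either. There are two possibilities.

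If $uy$ is not crossed, we may assume by symmetry that $g(u),g(y)\geq0$. Then each step requires $g(z)<0$ and increases $g(z)$. If instead $\{g(u),g(y)\}=\{1,-1\}$, then each step decreases $|g(z)|$ by one. In both cases only finitely many steps are possible, which is a contradiction.
\end{proof}

\begin{corollary}\label{cor:same}
Let $m\geq1$, and let $X,Y$ be strip fans of index at most $m$ with the same support. Then they have descendants of index at most $m$ in which the edges of index $m$ have the same union.
\end{corollary}

\begin{proof}
Choose $B$ so large that $X$ and $Y$ are $K$-bounded. Apply Proposition \ref{prop:insert} to each fan, successively for all the finitely many $g\in L$. We obtain $K$-bounded descendants in which no $g\in L$ crosses an edge.

In either descendant, the edges of index $m$ are exactly the edges lying in a plane $g=0$ with $g\in L$ primitive. Since $g$ crosses no edge, the intersection of such a plane with the support is a union of cones of dimension at most two. The union of the edges in the plane is thus the two-dimensional part of this intersection, which depends only on the support.
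\end{proof}

\section{The strong factorization theorem}\label{sec:proof}

\subsection{Fans of index one}

\begin{proposition}\label{prop:one}
Two strip fans $X,Y$ of index at most $1$ with the same support are confluent.
\end{proposition}

\begin{proof}
We argue in the plane $H=1$, where $X$ and $Y$ triangulate the same region $R$. By Corollary \ref{cor:same}, we may assume that the non-vertical edges of $X$ and of $Y$ have the same union $\Lambda$. Every vertex of either fan lies in $\Lambda$.

Call \emph{cell} the closure of a connected component of $R\setminus\Lambda$. A triangle has at most one vertical edge. So, in each of the two fans, a cell is either one triangle or the union of two triangles with a common vertical edge. In the second case the endpoints of this edge are the only two vertices of the cell with the same value of $\theta$. The triangulation of a cell is therefore determined by the vertices in it. Hence $X=Y$ as soon as $X$ and $Y$ have the same vertices.

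Suppose that a vertex $v$ of $Y$ is not a vertex of $X$. Then $v$ is interior to a non-vertical edge $e$ of $X$. Let $T$ be any triangle of $X$ containing $e$, and let $C$ be its cell. The boundary of $C$ is straight at $v$. So in $Y$ the cell $C$ consists of two triangles, whose common vertical edge is $vv'$ for some vertex $v'$. It follows that, as a polygon, $C$ is a triangle with corners $x,x',v'$, where $v$ is interior to the side $xx'$ and $\theta(x)<\theta(v')<\theta(x')$.

The only vertical segment which divides $C$ into two triangles is $vv'$, and $v$ is not a vertex of $X$. Hence $T=C$ and $e=xx'$. The triangle $T$ has no vertical edge, and $e$ is its widest edge. By Lemma \ref{lem:triangle}(iii), the coordinates of $c$ at $x$ and $x'$ are both $1$ or both $-1$. So the cut of $e$ in $T$ is vertical, and it is therefore $vv'$.

This applies to every triangle of $X$ containing $e$. Thus blowing up $e$ adds the vertex $v$ to $X$, keeps the index at most $1$, and does not change $\Lambda$. Repeating this step, and its counterpart with $X$ and $Y$ exchanged, we reach fans with the same vertices.
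\end{proof}

\subsection{The inductive step}

\begin{lemma}\label{lem:collar}
Let $m\geq 2$. Let $X,Y$ be strip fans of index at most $m$, with the same support and the same edges of index $m$. Let $e$ be an edge of index $m$ which has maximal width both among the edges of $X$ and among the edges of $Y$. Then $e$ lies in the same triangles in $X$ and in $Y$.
\end{lemma}

\begin{proof}
Let $e=u_1u_2$. Since the supports agree, $X$ has a triangle on a given side of $e$ if and only if $Y$ does. Let $u_1u_2u_3\in X$ and $u_1u_2u_3'\in Y$ be on the same side. Both triples are bases of $\Z^3$, so
\[
u_3=u_3'+iu_1+ju_2\qquad\text{for some } i,j\in\Z .
\]
By Lemma \ref{lem:triangle}(iii), for a suitable sign we have
\[
\pm c=b_1u_1+b_2u_2-mu_3=b_1'u_1+b_2'u_2-mu_3',
\]
with $b_1,b_2,b_1',b_2'\in[0,m]$. Comparing coefficients gives $b_1'=b_1-mi$.

Suppose $i\neq0$. Exchanging $X$ and $Y$ if necessary, we may assume $i>0$. Then $i=1$ and $b_1=m$. The edge $u_2u_3$ of $X$ thus has index $m$, so it is also an edge of $Y$. But for small $\varepsilon>0$ its point
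\[
u_2+\varepsilon u_3=\varepsilon u_1+(1+\varepsilon j)u_2+\varepsilon u_3'
\]
is interior to the triangle $u_1u_2u_3'$ of $Y$. This is a contradiction. Hence $i=0$, and in the same way $j=0$.
\end{proof}

\begin{theorem}\label{thm:strip}
Two strip fans with the same support are confluent.
\end{theorem}

\begin{proof}
We argue by induction on a common bound $m\geq1$ for the indices. The case $m=1$ is Proposition \ref{prop:one}. Let $m\geq2$, and let $X,Y$ have index at most $m$.

We first arrange that $X$ and $Y$ have the same edges of index $m$. Let $E_X$ and $E_Y$ be the subfans generated by these edges. By Corollary \ref{cor:same} we may assume that $|E_X|=|E_Y|$. By Lemma \ref{lem:dim2}, $E_X$ and $E_Y$ have a common descendant $E_0$. Choose $\delta>0$ smaller than the width of every edge of $E_0$.

Every edge bisected on the way from $E_X$ or $E_Y$ to $E_0$ contains an edge of $E_0$, so it has width greater than $\delta$. Bisections of different edges commute. Hence repeatedly bisecting all the edges of width greater than $\delta$ gives the same result, whether we start from $E_X$, from $E_Y$ or from $E_0$. So the descendants $X_\delta$ and $Y_\delta$ of Proposition \ref{prop:sweep} have the same edges of index $m$.

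It now suffices to treat pairs $X,Y$ of index at most $m$ with the same support and the same set $E$ of edges of index $m$. We do so by a second induction, on the cardinality of $E$. If $E$ is empty, both fans have index at most $m-1$ and the first induction applies.

Otherwise choose $e\in E$ of largest width, say $\lambda$. Replace $X,Y$ by the descendants $X_\lambda,Y_\lambda$ of Proposition \ref{prop:sweep}. This does not change $E$, and $e$ now has maximal width among all the edges of either fan. By Lemma \ref{lem:collar}, $e$ lies in the same triangles in both.

The fans $(X\setminus e)^+$ and $(Y\setminus e)^+$ are then strip fans, possibly without triangles, with the same support and of index at most $m$. In both, the edges of index $m$ are the members of $E\setminus\{e\}$ which are contained in this support. By the second induction, these two fans are confluent. By Lemma \ref{lem:pure}, so are $X\setminus e$ and $Y\setminus e$. By Lemma \ref{lem:excision}, so are $X$ and $Y$.
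\end{proof}

\subsection{Arbitrary fans}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:DP} we may assume that $X$ subdivides $Y$. It is therefore enough to show that two regular subdivisions $X,Y$ of a regular fan $\Sigma$ are confluent. We use induction on the number of triangles of $\Sigma$. If there are none, Lemma \ref{lem:dim2} applies.

Let $\sigma$ be a triangle of $\Sigma$. Identify the lattice spanned by its vertices with $\Z^3$, by sending the vertices to the basis
\[
(1,0,0),\qquad(1,0,1),\qquad(0,1,0).
\]
The restrictions of $X$ and $Y$ to $\sigma$ become strip fans with the same support. By Theorem \ref{thm:strip} they have a common descendant $Z$. After one more blow-up we may assume that $Z$ has more than one triangle. Performing the corresponding blow-ups in the whole of $X$ and $Y$, we may assume that both fans restrict to $Z$ on $\sigma$.

Every triangle of $Z$ has an edge which meets the relative interior of $\sigma$. In either fan, such an edge lies only in triangles of $Z$. Delete all these edges one after another, together with the triangles containing them. What remains of $X$ and $Y$ are two regular subdivisions of $\Sigma\setminus\{\sigma\}$, together with the same isolated rays. These fans are confluent by induction. Applying Lemma \ref{lem:excision} once for each deleted edge, we conclude that $X$ and $Y$ are confluent.
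\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Confluence of Schauder bases}

\begin{theorem}\label{thm:bases}
Let $A$ be a finitely presented $\ell$-group of dimension at most three, or a finitely presented MV-algebra of dimension at most two. Then any two Schauder bases of $A$ have a common refinement.
\end{theorem}

\begin{proof}
By section \ref{sec:MV}, the case of MV-algebras follows from that of $\ell$-groups. Let the two bases come from regular fans $X$ and $Y$. The resulting isomorphism $G(Y)\to G(X)$ is composition with a homeomorphism $\varphi:|X|\to|Y|$. By Lemma \ref{lem:DP}(i), after refining the first basis we may assume that $\varphi$ is linear on each cone of $X$.

Both $\varphi$ and $\varphi^{-1}$ send lattice points to lattice points. So the lattice points of each image cone are the non-negative integer combinations of the images of the vertices, and $\varphi(X)$ is a regular fan with support $|Y|$. Its hats correspond to those of $X$. By Theorem \ref{thm:main}, $\varphi(X)$ and $Y$ have a common descendant, whose hats form the required refinement.
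\end{proof}

\begin{corollary}\label{cor:iso}
Let $A$ and $A'$ be as in Theorem \ref{thm:bases}, with Schauder bases $\mathcal B$ and $\mathcal B'$. Every isomorphism $A\to A'$ maps some refinement of $\mathcal B$ onto some refinement of $\mathcal B'$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:bases} to $\mathcal B'$ and the image of $\mathcal B$.
\end{proof}

In particular, every automorphism of the free MV-algebra on two generators, or of the free $\ell$-group on three generators, is a bijection between two refinements of one fixed basis.

The theorem also applies to the local algebras of \cite{CR}. Such an algebra has the form $\Gamma(\Z\times_{\mathrm{lex}}G,(k,g))$ (see \cite{DEG}), and its radical is the positive cone of $G$. Suppose that $G$ is finitely presented of dimension at most three. Its Schauder bases then lie in the radical, and any two of them can be made equal by starrings computed with the MV-operations $\ominus$ and $\wedge$.

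\subsection{Birational maps of threefolds}

Blowing up an edge of a regular fan in $\R^3$ amounts to blowing up an invariant curve of the associated toric threefold. So Theorem \ref{thm:main} shows that a proper equivariant birational map between smooth toric threefolds is a sequence of blow-ups of invariant curves, followed by the inverse of such a sequence.

To pass to arbitrary threefolds we use the following theorem.

\begin{theorem}[Cutkosky \cite{Cutkosky}]\label{thm:cutkosky}
Let $V\to W$ be a birational morphism of smooth projective threefolds over an algebraically closed field of characteristic zero. There are sequences of blow-ups with smooth centres $V_1\to V$ and $W_1\to W$ with the following property. The induced map $V_1\to W_1$ is a morphism, and it is toroidal with respect to a simple normal crossings divisor $D$ on $W_1$ and its inverse image, which also has simple normal crossings.
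\end{theorem}

Cutkosky points out that this reduces Hironaka's problem for threefolds to Oda's conjecture. We spell out the deduction.

\begin{theorem}\label{thm:threefolds}
Let $\psi:V\dashrightarrow W$ be a birational map between smooth projective threefolds over an algebraically closed field of characteristic zero. There is a smooth projective threefold $U$ with morphisms $\alpha:U\to V$ and $\beta:U\to W$, each a composite of blow-ups with smooth centres, such that $\psi=\beta\circ\alpha^{-1}$.
\end{theorem}

\begin{proof}
By Hironaka's elimination of indeterminacy \cite{Hironaka} and Theorem \ref{thm:cutkosky}, after smooth blow-ups of $V$ and $W$ we may assume that $\psi$ is a toroidal morphism, with respect to a divisor $D$ on $W$. We use the standard dictionary for toroidal embeddings (\cite[Chapter II]{KKMS}, \cite[Section 1]{AKMW}). The pair $(W,D)$ has a regular cone complex $Y$ of dimension at most three, and the proper birational toroidal morphism $\psi$ is the modification given by a regular subdivision $X$ of $Y$. The star subdivision at the sum of the vertices of a cone corresponds to the blow-up of a smooth closed stratum.

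Two cones of $Y$ may have the same vertices, so $Y$ need not be a fan. To remedy this, replace $Y$ by its barycentric subdivision $Y'$, which is a sequence of such star subdivisions. Each component of $D$ defines a function $x_i$ on $|Y|$, linear on each cone, and the walls of $Y'$ are given by the differences $x_i-x_j$. The proof of Lemma \ref{lem:DP}(i) applies unchanged to these differences. It yields a descendant $X'$ of $X$ which subdivides $Y'$.

The cones of $Y'$ are determined by their vertices. Sending these vertices to the standard basis of some $\R^n$ therefore realizes $Y'$ and $X'$ as regular fans with the same support. By Theorem \ref{thm:main} they have a common descendant. The corresponding modification of $W$ is the required $U$.
\end{proof}

\section{Conclusions}

Up to dimension three, the comparison of two Schauder bases never requires undoing a case distinction. The same combinatorial fact gives strong factorization for toric threefolds and, through toroidalization, for smooth projective threefolds in characteristic zero.

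Our argument does not extend as it stands to cones of dimension four. Lemma \ref{lem:global} uses the fact that the crossed edges are arranged along a line. Lemma \ref{lem:local} and Proposition \ref{prop:sweep} use the few possible sign patterns of three coordinates. We leave Oda's conjecture in higher dimension open, and with it the confluence of Schauder bases of MV-algebras of dimension three or more.

\begin{thebibliography}{99}

\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W\l odarczyk, Torification and factorization of birational maps, \emph{J. Amer. Math. Soc.} 15 (2002), 531--572.

\bibitem{AMR} D. Abramovich, K. Matsuki and S. Rashid, A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension, \emph{Tohoku Math. J.} 51 (1999), 489--537.

\bibitem{AP} K. Adiprasito and I. Pak, All triangulations have a common stellar subdivision, arXiv:2404.05930.

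\bibitem{Baker} K. A. Baker, Free vector lattices, \emph{Canad. J. Math.} 20 (1968), 58--66.

\bibitem{Beynon} W. M. Beynon, Applications of duality in the theory of finitely generated lattice-ordered abelian groups, \emph{Canad. J. Math.} 29 (1977), 243--254.

\bibitem{CR} O. Caramello and A. C. Russo, On the geometric theory of local MV-algebras, \emph{J. Algebra} 479 (2017), 263--313.

\bibitem{Christensen} C. Christensen, Strong domination/weak factorization of three dimensional regular local rings, \emph{J. Indian Math. Soc.} 45 (1981), 21--47.

\bibitem{CDM} R. Cignoli, I. M. L. D'Ottaviano and D. Mundici, \emph{Algebraic Foundations of Many-Valued Reasoning}, Kluwer, 2000.

\bibitem{Cutkosky} S. D. Cutkosky, Toroidalization of dominant morphisms of 3-folds, \emph{Mem. Amer. Math. Soc.} 190 (2007), no. 890.

\bibitem{Danilov} V. I. Danilov, The birational geometry of toric 3-folds, \emph{Math. USSR-Izv.} 21 (1983), 269--280.

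\bibitem{DK} S. Da Silva and K. Karu, On Oda's strong factorization conjecture, \emph{Tohoku Math. J.} 63 (2011), 163--182.

\bibitem{DP} C. De Concini and C. Procesi, Complete symmetric varieties II, \emph{Adv. Stud. Pure Math.} 6 (1985), 481--513.

\bibitem{DEG} A. Di Nola, I. Esposito and B. Gerla, Local algebras in the representation of MV-algebras, \emph{Algebra Universalis} 56 (2007), 133--164.

\bibitem{DL} A. Di Nola and A. Lettieri, Perfect MV-algebras are categorically equivalent to abelian $\ell$-groups, \emph{Studia Logica} 53 (1994), 417--432.

\bibitem{Hironaka} H. Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, \emph{Ann. of Math.} 79 (1964), 109--326.

\bibitem{Karu} K. Karu, Local strong factorization of toric birational maps, \emph{J. Algebraic Geom.} 14 (2005), 165--175.

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal Embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

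\bibitem{Matsuki} K. Matsuki, Correction: A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension, \emph{Tohoku Math. J.} 52 (2000), 629--631.

\bibitem{Morelli} R. Morelli, The birational geometry of toric varieties, \emph{J. Algebraic Geom.} 5 (1996), 751--782.

\bibitem{Mundici86} D. Mundici, Interpretation of AF $C^*$-algebras in \L ukasiewicz sentential calculus, \emph{J. Funct. Anal.} 65 (1986), 15--63.

\bibitem{Mundici11} D. Mundici, \emph{Advanced \L ukasiewicz Calculus and MV-algebras}, Springer, 2011.

\bibitem{Oda} T. Oda, \emph{Torus Embeddings and Applications} (based on joint work with K. Miyake), Tata Institute of Fundamental Research, 1978.

\bibitem{Panti} G. Panti, A geometric proof of the completeness of the \L ukasiewicz calculus, \emph{J. Symbolic Logic} 60 (1995), 563--578.

\bibitem{Rivara} M.-C. Rivara, Algorithms for refining triangular grids suitable for adaptive and multigrid techniques, \emph{Internat. J. Numer. Methods Engrg.} 20 (1984), 745--756.

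\bibitem{Wlodarczyk} J. W\l odarczyk, Decomposition of birational toric maps in blow-ups and blow-downs, \emph{Trans. Amer. Math. Soc.} 349 (1997), 373--411.

\end{thebibliography}

\end{document}
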